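\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prpn}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{cord}{Corollary D}
\numberwithin{equation}{section}

\newcommand{\wt}{\widetilde}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ind}{\mathtt{ind}}
\newcommand{\cat}{\mathtt{cat}}
\newcommand{\TC}{\mathtt{TC}}
\newcommand{\imm}{\mathtt{imm}}

\title{On the Borsuk--Ulam index and Lusternik--Schnirelmann category of real Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Grassmannian $G_{n,k}$ of $k$-planes in $\R^n$ and its double cover $\wt G_{n,k}$. For every fixed $k\geq 2$ we prove that the Borsuk--Ulam index of $\wt G_{n,k}$ and the Lusternik--Schnirelmann category of $G_{n,k}$ are $k(n-k)-O(\log n)$, and that a logarithmic defect does occur for almost all $n$. The topological complexity and the immersion dimension of $G_{n,k}$ are $2k(n-k)-O(\log n)$. We also prove a Borsuk--Ulam theorem for products of $k$ spheres and arbitrary representations of $\Z_2^k$ which is sharp up to a logarithm. As an application, Ramos's conjecture on equipartitions of masses by $k$ hyperplanes holds for each $k$ up to an additive logarithmic error.
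\end{abstract}

\section{Introduction}

The Grassmann manifold $G_{n,k}$ of $k$-planes in $\R^n$ has dimension $d=k(n-k)$. It is doubly covered by the manifold $\wt G_{n,k}$ of oriented $k$-planes. Much of the work on the mod $2$ cohomology of these spaces is aimed at geometric invariants, of which we consider four. The \emph{index} $\ind(\wt G_{n,k})$ is the least $m$ for which there is a map $\wt G_{n,k}\to S^m$ that changes sign when the orientation is reversed. The \emph{category} $\cat(X)$ is the least $m$ such that $X$ is covered by $m+1$ open sets contractible in $X$. The \emph{topological complexity} $\TC(X)$ is the least $m$ such that $X\times X$ is covered by $m+1$ open sets on each of which the two projections are homotopic. Finally, $\imm(X)$ is the least $m$ such that $X$ immerses in $\R^m$.

Basu and Chakraborty \cite{BC} found the degrees of the indecomposables of $H^*(\wt G_{n,3};\Z_2)$ and used them to estimate the cup-length. The ring and its cup-length are now known \cite{MW,CP}, and the case $k=4$ is studied in \cite{JOPS,Sub}. The problem of finding $\cat(G_{n,k})$ goes back to Berstein \cite{Ber}, and the standard lower bounds are the cup-length estimates of Hiller \cite{Hil} and Stong \cite{Sto}. Mod $2$ cohomology also underlies the bounds for $\TC(G_{n,k})$ in \cite{Pav} and for $\imm(G_{n,k})$ in \cite{HS}.

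There is a limit to what such calculations can give. Since $w_1^{2^t}=0$ when $n\leq 2^t$, the height of $w_1$, which is the classical lower bound for the index, is less than $2n$ whatever $k$ is. For the same reason the cup-length of $G_{n,k}$ is less than $d/2+n$. We show that the true values are close to $d$ (cf.\ Theorems \ref{lower} and \ref{upper}). Here $\alpha(n)$ is the number of ones in the binary expansion of $n$, and logarithms are to base $2$.

\begin{thma}
For each $k\geq2$ there is a constant $C$ such that, for all $n\geq 2k$ and $d=k(n-k)$,
\[
d-C\log n\;\leq\;\ind(\wt G_{n,k})\;\leq\;\cat(G_{n,k})\;\leq\; d-\tfrac12\lfloor k/2\rfloor\,\alpha(n-1)+\tfrac12k^2 .
\]
\end{thma}

The integers with $\alpha(n-1)\geq\frac13\log n$ have density one. Thus $d-\cat(G_{n,k})$ has order exactly $\log n$ for almost all $n$. On the other hand, we shall see that it stays bounded along an infinite sequence of $n$. The same method determines the other two invariants to the same accuracy.

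\begin{thmb}
For each $k\geq2$ there is a constant $C$ such that, for all $n\geq2k$, both $\TC(G_{n,k})$ and $\imm(G_{n,k})$ lie between $2d-C\log n$ and $2d$.
\end{thmb}

The statement on immersions is of interest mainly for odd $k$, since for even $k$ Pontryagin classes and integrality theorems already give strong bounds (cf.\ \cite{Wal}). Our constants grow rapidly with $k$, so we obtain nothing when $k$ is comparable to $n$, and we do not determine exact values.

The lower bound in Theorem A is an instance of a general principle. For a non-empty subset $\chi$ of $[k]=\{1,\dots,k\}$, let $\R_\chi$ be the line on which $\Z_2^k=\{\pm1\}^k$ acts by the product of the coordinates in $\chi$. Let $U=\bigoplus_\chi m_\chi\R_\chi$. If $\sum_{\chi\subseteq I}m_\chi>\sum_{i\in I}n_i$ for some $I\subseteq[k]$, then general position on $\prod_{i\in I}\R P^{n_i}$ gives an equivariant map $S^{n_1}\times\dots\times S^{n_k}\to U$ without zeros. Up to a logarithm, such a map exists in no other case (cf.\ Theorem \ref{BU}).

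\begin{thmc}
For each $k\geq2$ there is a constant $C$ with the following property. Put $N=2+n_1+\dots+n_k$, and suppose that
\[
\sum_{\chi\subseteq I}m_\chi\;\leq\;\sum_{i\in I}n_i-C\log N\qquad\text{for all non-empty }I\subseteq[k].
\]
Then every $\Z_2^k$-equivariant map $S^{n_1}\times\dots\times S^{n_k}\to\bigoplus_\chi m_\chi\R_\chi$ has a zero.
\end{thmc}

The Hurwitz--Radon maps $S^{2^t-1}\times S^{2t-1}\to S^{2^t-1}$ show that the logarithm is needed. Theorem C forces sections of many homogeneous bundles over $G_{n,k}$ to vanish (cf.\ Corollary \ref{bundles}). It also applies to the Gr\"unbaum--Hadwiger--Ramos problem. Let $\Delta(j,k)$ be the least $n$ such that any $j$ masses in $\R^n$ can be simultaneously cut into $2^k$ equal parts by $k$ hyperplanes. Ramos \cite{Ram} showed that $\Delta(j,k)\geq\lceil(2^k-1)j/k\rceil$ and conjectured equality. The best general upper bound known to us is $j+(2^{k-1}-1)2^{\lfloor\log j\rfloor}$, from \cite{MVZ}; see \cite{BFHZ} for a survey. We prove the conjecture asymptotically (cf.\ Corollary \ref{ramos}).

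\begin{cord}
For each fixed $k\geq 2$ we have $\Delta(j,k)=\frac{2^k-1}{k}\,j+O(\log j)$ as $j\to\infty$.
\end{cord}

The proofs have two ingredients. The mod $2$ Euler class of $U$ is a product of linear forms. We show that if an equivariant map without zeros exists, then the same product \emph{over the integers} vanishes modulo $2^r$, once its exponents are raised by $O(r)$ (cf.\ Theorem \ref{div}). The idea of using Euler classes in a complex oriented theory for such problems is due to Astey \cite{Ast} and Davis \cite{Dav84}, who treated two projective spaces with Brown--Peterson cohomology. The closest earlier work is \cite{Dav18}, where Davis uses more factors to bound the higher topological complexity of projective spaces. We use Morava $E$-theory, where Drinfeld's theorem on level structures \cite{Dri} replaces explicit calculation.

The second ingredient is that a product of linear forms has coefficients of small $2$-adic valuation throughout its Newton polytope (cf.\ Theorem \ref{val}). This is a $2$-adic relative of a theorem of Duistermaat and van der Kallen \cite{DK}. For Theorems A and B only multinomial coefficients occur, so these two theorems do not depend on \S\ref{derham}.

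\section{Cohomology of some auxiliary spaces}

\subsection{Preliminaries}

Let $k\geq2$ and $\Gamma=\Z_2^k$, where $\Z_2=\Z/2$. All constants depend only on $k$. The letter $\chi$ runs over the non-empty subsets of $[k]$, and $\C_\chi=\R_\chi\otimes\C$. On a product of $k$ spheres, the $i$th generator of $\Gamma$ acts antipodally on the $i$th factor. In $\Z[x_1,\dots,x_k]$ we put
\[
\ell_\chi=\sum_{i\in\chi}x_i,\qquad D=\prod_\chi\ell_\chi,\qquad \kappa=\deg D=2^k-1 .
\]
Since $D\not\equiv0\pmod 2$, it is not a zero divisor modulo any power of $2$. We write $\nu$ for the $2$-adic valuation. Legendre's formula gives
\begin{equation}\label{legendre}
\nu\binom{m}{a_1,\dots,a_s}=\alpha(a_1)+\dots+\alpha(a_s)-\alpha(m).
\end{equation}

\begin{lmm}\label{digits}
If $a$ is a positive multiple of $2^e$ and $0<|u|<2^{e-1}$, then $\alpha(a+u)>\alpha(a)$.
\end{lmm}
\begin{proof}
This is clear for $u>0$. For $u<0$ we have $\alpha(a+u)=\alpha(a-2^e)+\alpha(2^e+u)$. The first term is at least $\alpha(a)-1$. The second is at least $2$, because $2^{e-1}<2^e+u<2^e$.
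\end{proof}

Let $V_k(\R^n)$ be the Stiefel manifold of orthonormal $k$-frames. Let $\gamma$ be the tautological bundle over $G_{n,k}$, and $\lambda=\det\gamma$. Then $\ind(\wt G_{n,k})\leq m$ if and only if $(m+1)\lambda$ has a nowhere zero section. The next two lemmas are standard.

\begin{lmm}\label{odd}
\textup{(i)} We have $\ind(\wt G_{n,k})\leq\cat(G_{n,k})$.\\
\textup{(ii)} If $\ind(\wt G_{n,k})\leq m$, there is a map $V_k(\R^n)\to S^m$ which is odd in each vector.\\
\textup{(iii)} If $\TC(G_{n,k})\leq m$, there is a map $V_k(\R^n)^2\to S^m$ which is odd in each of the $2k$ vectors.
\end{lmm}
\begin{proof}
If a line bundle is trivial on each of $m+1$ open sets covering the base, a partition of unity gives a nowhere zero section of the sum of $m+1$ copies of it. Applied to $\lambda$, this proves (i). For (ii), compose with $V_k(\R^n)\to\wt G_{n,k}$. For (iii), apply the same remark to $\mathrm{pr}_1^*\lambda\otimes\mathrm{pr}_2^*\lambda$, which is trivial wherever the projections are homotopic.
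\end{proof}

\begin{lmm}\label{extend}
Let $X$ be a product of $k$ spheres, and let $Z\subseteq X$ be defined by some equations $\langle v_i,v_j\rangle=0$. If there is a nowhere zero $\Gamma$-map from $Z$ to a representation $U$, then there is one from $X$ to $U\oplus\bigoplus_{i<j}\R_{\{i,j\}}$.
\end{lmm}
\begin{proof}
Extend the map to $X$ by Tietze's theorem and average over $\Gamma$. Then adjoin the equations of $Z$ as further coordinates.
\end{proof}

\subsection{Products of spheres and their Morava $E$-theory}

Let $W$ be the ring of Witt vectors of $\overline{\mathbb F}_2$, and let $E$ be Morava $E$-theory of height $k$ at the prime $2$. It is complex oriented and even periodic, with $E^0=W[[u_1,\dots,u_{k-1}]]$. Its formal group law $F$ is the universal deformation of one of height $k$ over $\overline{\mathbb F}_2$. Let $e_\chi\in A:=E^0(B\Gamma)$ be the Euler class of $\C_\chi$, and put $e_i=e_{\{i\}}$ and $e_\emptyset=0$. By \cite[\S5]{HKR} we have $E^1(B\Gamma)=0$ and
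\[
A=E^0[[e_1,\dots,e_k]]/([2](e_1),\dots,[2](e_k)).
\]
The class $e_\chi$ is the $F$-sum of the $e_i$ with $i\in\chi$.

Let $\rho(t)$ be the remainder of $[2](t)$ under Weierstrass division by $t\prod_\chi(t-e_\chi)$. Let $\mathfrak a\subset A$ be the ideal generated by the coefficients of $\rho$. By construction, $R=A/\mathfrak a$ classifies deformations with a Drinfeld basis of the $2$-torsion. We need the following result \cite[Proposition 4.3]{Dri}.

\begin{thm}[Drinfeld]
The ring $R$ is a complete regular local ring of dimension $k$, and $e_1,\dots,e_k$ form a regular system of parameters.
\end{thm}

It has the following known consequence (cf.\ \cite{Yos}).

\begin{lmm}\label{presentation}
There are power series $z_\chi=\ell_\chi+(\text{terms of degree}\geq2)$ and a unit $u$ in $S=W[[x_1,\dots,x_k]]$ such that
\[
S/(2-\theta)\cong R,\qquad\text{where }\theta=u\prod_\chi z_\chi ,
\]
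by an isomorphism sending $x_i$ to $e_i$ and $z_\chi$ to $e_\chi$.
\end{lmm}
\begin{proof}
The map $S\to R$ with $x_i\mapsto e_i$ is onto, and its kernel is a prime of height one. Lifts $z_\chi$ of the stated form exist because $F$ is additive to first order. Over $R$, the series $[2](t)$ is divisible by $t\prod_\chi(t-e_\chi)$. Both have Weierstrass degree $2^k$, so the quotient is a unit. Comparing coefficients of $t$, we find that $2$ is a unit multiple of $\prod_\chi e_\chi$. Hence $2-\theta$ lies in the kernel for a suitable $u$. It is not in the square of the maximal ideal of $S$, so it is prime and generates the kernel.
\end{proof}

The $e_i$ do not form a regular sequence in $A$. We show next that this costs only a bounded factor. Let $S(\cdot)$ denote the unit sphere, and let $\varepsilon=\prod_\chi e_\chi$.

\begin{prpn}\label{gysin}
There is an integer $c_0=c_0(k)$ such that, for all $n_1,\dots,n_k\geq1$, the kernel of
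\[
A/(e_1^{n_1},\dots,e_k^{n_k})\longrightarrow E^0\Big(E\Gamma\times_\Gamma\prod_iS(n_i\C_{\{i\}})\Big)
\]
is killed by $\varepsilon^{c_0}$.
\end{prpn}
\begin{proof}
The polynomial $\rho$ has degree less than $2^k$, and it vanishes at $e_\emptyset$ and at all the $e_\chi$. So the Vandermonde determinant $\delta$ of these $2^k$ elements kills $\mathfrak a$. A difference $a-b$ is a unit multiple of $a-_Fb$. Hence $\delta$ is a unit multiple of $\varepsilon^{2^{k-1}}$.

Put $A_j=A/(e_1^{n_1},\dots,e_j^{n_j})$, and let $H_j$ be $E^0\oplus E^1$ of $E\Gamma\times_\Gamma\prod_{i\leq j}S(n_i\C_{\{i\}})$. We claim that the kernel and cokernel of $\iota_j:A_j\to H_j$ are killed by $\delta^{b_j}$, where $b_0=0$ and $b_{j+1}=3b_j+1$. This holds for $j=0$. Assume it for some $j<k$, and write $b=b_j$ and $w=e_{j+1}^{n_{j+1}}$.

As $R$ is regular, $w$ is not a zero divisor on $A_j/\mathfrak aA_j$. So $\delta$ kills the kernel of $w$ on $A_j$. Let $h\in H_j$ and write $\delta^bh=\iota_ja$. If $wh=0$, then $w\delta^ba=0$, so $\delta^{b+1}a=0$ and $\delta^{2b+1}h=0$. The Gysin sequence
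\[
0\to H_j/wH_j\to H_{j+1}\to\ker(w:H_j\to H_j)\to0
\]
now shows that $\delta^{3b+1}$ kills the cokernel of $\iota_{j+1}$. If $\iota_ja'=wh$, with $h$ and $a$ related as before, then $\delta^b(\delta^ba'-wa)=0$. So $\delta^{2b}$ kills the kernel of $\iota_{j+1}$. This proves the claim, and the case $j=k$ gives the result.
\end{proof}

\begin{thm}\label{div}
There is an integer $c=c(k)\geq1$ with the following property. If there is a nowhere zero $\Gamma$-map
\[
S^{2n_1-1}\times\dots\times S^{2n_k-1}\longrightarrow\bigoplus_\chi m_\chi\C_\chi ,
\]
then for every $r\geq1$ we have, in $\Z[x_1,\dots,x_k]$,
\[
D^{cr}\prod_\chi\ell_\chi^{m_\chi}\in(2^r,x_1^{n_1},\dots,x_k^{n_k}).
\]
\end{thm}
\begin{proof}
The map shows that the Euler class $\prod e_\chi^{m_\chi}$ lies in the kernel considered in Proposition \ref{gysin}. Put $p_\chi=m_\chi+c_0$, $p=\sum p_\chi$ and $g=\prod z_\chi^{p_\chi}$. By that proposition and Lemma \ref{presentation}, we have $g=(2-\theta)h$ in $W[x]/(x_1^{n_1},\dots,x_k^{n_k})$ for some $h$. This graded ring is torsion free and $\theta$ is nilpotent in it. Thus $h=\sum_{i\geq0}2^{-i-1}g\theta^i$ after inverting $2$.

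The series $g\theta^i$ begins in degree $p+\kappa i$. Take the component of $h$ of degree $p+\kappa r$ and multiply it by $2^{r+1}$. With subscripts denoting homogeneous components, we obtain
\begin{equation}\label{G}
G:=\sum_{s=0}^r2^s\,(g\theta^{r-s})_{p+\kappa r}\in(2^{r+1},x_1^{n_1},\dots,x_k^{n_k})\subset W[x].
\end{equation}

The component in the $s$th term lies $\kappa s$ degrees above the lowest component of $u^{r-s}\prod z_\chi^{p_\chi+r-s}$. So at most $\kappa s$ of the factors $z_\chi$ can contribute anything other than $\ell_\chi$ to it. It therefore equals $h_s\prod\ell_\chi^{p_\chi+r-2^ks}$ in $W[x][1/D]$, for some $h_s\in W[x]$. Moreover $h_0$ is a unit of $W$. Hence
\[
G=\prod_\chi\ell_\chi^{p_\chi+r}\cdot\sum_{s=0}^rh_sT^s,\qquad T=2D^{-2^k}.
\]
Regarded as a polynomial in an indeterminate $T$ over $W[x]$, the last sum has an inverse $H$ modulo $T^{r+1}$, of degree at most $r$. After substituting for $T$, the element $D^{2^kr}H$ lies in $W[x]$, and
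\[
G\cdot D^{2^kr}H\equiv\prod_\chi\ell_\chi^{p_\chi+(2^k+1)r}\pmod{2^{r+1}}.
\]
This congruence holds in $W[x][1/D]$. It holds in $W[x]$ too, since $D$ is not a zero divisor modulo $2^{r+1}$. So the right hand side lies in the ideal in \eqref{G}. Membership in this ideal is tested on each coefficient, so it also holds over $\Z$. We may take $c=c_0+2^k+1$.
\end{proof}

\subsection{The complement of $D=0$ and its de Rham cohomology}\label{derham}

To use Theorem \ref{div} for arbitrary $m_\chi$ we need the following result, whose proof occupies this subsection.

\begin{thm}\label{val}
There is a constant $C_1=C_1(k)$ with the following property. Let $m_\chi\geq0$ and $n_i\geq1$ be integers such that
\begin{equation}\label{hall}
\sum_{\chi\subseteq I}(m_\chi+k)<\sum_{i\in I}n_i\qquad\text{for all non-empty }I\subseteq[k].
\end{equation}
If $r\geq C_1\log(2+\sum m_\chi)$, then $\prod_\chi\ell_\chi^{m_\chi}\notin(2^r,x_1^{n_1},\dots,x_k^{n_k})$.
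\end{thm}

We borrow two ideas from Monsky--Washnitzer cohomology \cite{MoWa}. Integration loses only logarithmically many $2$-adic digits, and Frobenius separates the constants from the higher cohomology. To avoid keeping track of constants we work with sequences.

Fix integers $r_\mu\geq1$ and $B_\mu>r_\mu$, for $\mu=1,2,\dots$, such that $r_\mu/\log B_\mu\to\infty$. Put
\[
\mathcal O_\mu=(\Z/2^{r_\mu})[x_1,\dots,x_k][1/D].
\]
An element of $\mathcal O_\mu$ has \emph{size at most $b$} if it is a linear combination of products of at most $b$ factors $\ell_\chi^{\pm1}$. A sequence $g_\mu\in\mathcal O_\mu$ is \emph{moderate} if $g_\mu$ has size at most $MB_\mu$, for some $M$ independent of $\mu$. Since $2^{r_\mu}=0$, we have the following estimate for any number of factors:
\begin{equation}\label{size}
\text{if every $g_i$ has size at most $4$, then $\textstyle\prod_i(1+2g_i)^{\pm1}$ has size at most $4r_\mu$.}
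\end{equation}

Write differential forms in terms of $\xi_i=\dd x_i/x_i$. The sequences of forms with moderate coefficients make up a complex. Let $\Omega$ be obtained from it by inverting the sequence of constants $q=(2^{\lceil\log B_\mu\rceil})_\mu$. It contains the ring
\[
\Lambda=\Big(\prod_\mu\Z/2^{r_\mu}\Big)[1/q].
\]
Our assumption on $r_\mu$ implies that $q$ is not nilpotent, so $\Lambda\neq0$. Odd integers are invertible in $\Lambda$.

We need two kinds of operators. Let $\phi$ be the pullback of forms along $x_i\mapsto x_i^2$. Next, for a non-empty $I\subsetneq[k]$, replace $x_i$ by $tx_i$ for $i\in I$, leaving the $\xi_i$ fixed. This sends $\ell_\chi$ to $t\ell_\chi$ if $\chi\subseteq I$, and to a polynomial in $t$ with constant term $\ell_{\chi\setminus I}$ otherwise. So it defines a ring homomorphism $\mathcal O_\mu\to\mathcal O_\mu((t))$. Let $s_I$ take the coefficient of $t^0$ in this expansion.

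\begin{lmm}\label{operators}
The maps $\phi$ and $s_I$ are $\Lambda$-linear chain maps $\Omega\to\Omega$ which fix $1$. Each $s_I$ is idempotent and commutes with $\phi$. If $I\subseteq J$, then $s_Is_J=s_Js_I$.
\end{lmm}
\begin{proof}
We have $\phi(\ell_\chi)=\ell_\chi^2(1+2g)$ with $g$ of size at most $4$. So $\phi$ is defined on $\mathcal O_\mu$, and by \eqref{size} it takes size $b$ to size at most $2b+4r_\mu$. An element of size at most $b$ has a pole of order at most $b$ in $t$, and each further order in the expansion introduces at most two factors. So $s_I$ takes size $b$ to size at most $3b$.

The expansion commutes with the derivations $x_i\partial/\partial x_i$, and with $\phi$ if we put $\phi(t)=t^2$. Hence $s_I$ commutes with $\dd$ and $\phi$. For $I\subseteq J$, make both substitutions at once, with parameters $t$ and $t'$. Each $\ell_\chi$ becomes a monomial in $t,t'$ times a unit of $\mathcal O_\mu[[t,t']]$. Both iterated expansions therefore agree with a single expansion in $\mathcal O_\mu[[t,t']][1/tt']$. Its constant term is both $s_Is_J$ and $s_Js_I$. For $I=J$ it is also $s_I$.
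\end{proof}

\begin{prpn}\label{weights}
We have $H^0(\Omega)=\Lambda$, and $\phi$ acts on $H^p(\Omega)$ as multiplication by $2^p$.
\end{prpn}
\begin{proof}
We first show that $H^p(\Omega)$ is spanned over $\Lambda$ by products of $p$ forms $\dd\log\ell_\chi$. We use induction on the number of variables, the case of no variables being trivial. Let $\Omega'$ be the complex in $x_1,\dots,x_{k-1}$. The linear forms involving $x_k$ are $y_a=x_k+a$, where $a$ is $0$ or some $\ell_\chi$ with $\chi\subseteq[k-1]$. For $a\neq a'$, the difference $a-a'$ has the form $\ell_\chi(1+2g)$, with $\chi\subseteq[k-1]$ and $g$ of size at most $2$. In particular it is a unit.

Every function thus has a unique partial fraction expansion in terms of $y_0^j$ with $j\in\Z$, and $y_a^j$ with $a\neq0$ and $j<0$. For a product of $b$ factors $y_a^{\pm1}$, only exponents $|j|\leq b$ occur. The coefficients are combinations of products of at most $2b$ factors $(a-a')^{\pm1}$. By \eqref{size}, a moderate sequence therefore has uniformly moderate coefficients, and exponents $j=O(B_\mu)$. Using $\dd x_k=\dd y_a-\dd a$, we get a decomposition of complexes
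\[
\Omega=\Omega'\ \oplus\ \bigoplus_a\Omega'\wedge\dd\log y_a\ \oplus\ \Omega''.
\]
Here $\Omega''$ consists of the moderate sums of terms $\eta\,y_a^j$ and $\eta\wedge y_a^j\,\dd\log y_a$, with $(a,j)$ as above, $j\neq0$, and $\eta$ a form in the first $k-1$ variables.

On the terms with given $(a,j)$, multiplication by $j$ is null-homotopic, through the map $\eta\wedge y_a^j\,\dd\log y_a\mapsto(-1)^{\deg\eta}\eta\,y_a^j$. For a given moderate sequence, one fixed power of $q$ is divisible in $\Z_{(2)}$ by every $j$ that occurs, for all $\mu$. So $\Omega''$ is acyclic, which completes the induction. In particular $H^0(\Omega)=\Lambda$.

Finally, $\phi(\dd\log\ell_\chi)=2\,\dd\log\ell_\chi+\dd\log(1+2g)$ with $g$ of size at most $4$. The series $\sum_{j\geq1}(-1)^{j-1}(2^j/j)g^j$ has $2$-integral coefficients, which vanish modulo $2^{r_\mu}$ for $j>2r_\mu$. It is therefore a moderate primitive of the last term. This proves the statement about $\phi$.
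\end{proof}

\begin{proof}[Proof of Theorem \ref{val}]
Suppose that no constant works. Then for each $\mu$ there are $m_\chi$ and $n_i$ satisfying \eqref{hall}, and an integer $r_\mu\geq\mu\log N_\mu$ where $N_\mu=2+\sum m_\chi$, such that
\[
f:=\prod_\chi\ell_\chi^{m_\chi}\in(2^{r_\mu},x_1^{n_1},\dots,x_k^{n_k}).
\]
Put $B_\mu=N_\mu+r_\mu$. Then $\log B_\mu\leq r_\mu/\mu+\log(1+r_\mu)$, so $r_\mu/\log B_\mu\to\infty$ and the constructions above apply.

\smallskip
\noindent\textbf{Step 1: a partition of unity.} Fix $\mu$. For $J\subseteq[k]$ let $M_J^p$ consist of the forms
\[
\frac{\prod_{i\in J}x_i^{n_i}}{fD^p}\;\eta
\]
that are homogeneous of degree $0$, where $\eta$ is a $p$-form in the $\xi_i$ with coefficients in $(\Z/2^{r_\mu})[x]$. Here the $\xi_i$ have degree $0$. Logarithmic differentiation shows that $\dd M_J^p\subseteq M_J^{p+1}$. The inclusions, taken with alternating signs, form a complex
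\[
0\to M^p_{[k]}\xrightarrow{\partial}\cdots\xrightarrow{\partial}\bigoplus_{|J|=2}M_J^p\xrightarrow{\partial}\bigoplus_{|J|=1}M_J^p\xrightarrow{\partial}M_\emptyset^p .
\]
It is a graded piece of a sum of Koszul complexes on $x_1^{n_1},\dots,x_k^{n_k}$, so it is exact except at $M^p_\emptyset$.

The assumption on $f$ says that $1=\sum_i\omega_{\{i\}}$ with $\omega_{\{i\}}\in M^0_{\{i\}}$. Since $\dd$ commutes with $\partial$, exactness gives, by induction on $|J|$, forms $\omega_J\in M_J^{|J|-1}$ such that
\begin{equation}\label{zigzag}
\dd\omega_J=\sum_{i\notin J}\pm\,\omega_{J\cup\{i\}}\qquad(\emptyset\neq J\subsetneq[k]),
\end{equation}
with the Koszul signs. As $\mu$ varies these forms are moderate, because they are homogeneous of degree $0$ and their denominators have degree $O(N_\mu)$. By \eqref{hall} for $I=[k]$ we have $M_{[k]}^{k-1}=0$. If $\emptyset\neq I\subseteq J$, then \eqref{hall} shows that the expansion of $\omega_J$ associated with $I$ involves only positive powers of $t$. Thus
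\begin{equation}\label{support}
\omega_{[k]}=0,\qquad\text{and}\qquad s_I\omega_J=0\ \text{ for }I\subseteq J.
\end{equation}

Let $K$ be the simplicial cochain complex over $\Lambda$ of the boundary of the simplex on $[k]$. It has a basis of elements $[J]$ of degree $|J|-1$, for $\emptyset\neq J\subsetneq[k]$. By \eqref{zigzag} and \eqref{support}, the assignment $[J]\mapsto\omega_J$ is a chain map $K\to\Omega$. It takes the cocycle $1=\sum_i[\{i\}]$ to $1$.

\smallskip
\noindent\textbf{Step 2: three diagrams.} Let $\sigma$ run over the chains, including the empty chain, in the poset $\mathcal P$ of non-empty proper subsets of $[k]$. Consider complexes $Y_\sigma$ with compatible maps $Y_\sigma\to Y_\tau$ for $\sigma\subseteq\tau$. Write $\mathrm{Tot}(Y)$ for the total complex of
\[
Y_\emptyset\to\bigoplus_{|\sigma|=1}Y_\sigma\to\dots\to\bigoplus_{|\sigma|=k-1}Y_\sigma ,
\]
formed with the usual simplicial signs.

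The first diagram is the constant one, $\Lambda$. For the second, let $K_\sigma$ be the quotient of $K$ by the span of those $[J]$ for which $J$ contains a member of $\sigma$. For the third, put $s_\sigma=\prod_{I\in\sigma}s_I$ and $\Omega_\sigma=s_\sigma\Omega$, with maps $s_\tau:\Omega_\sigma\to\Omega_\tau$. This makes sense by Lemma \ref{operators}. By \eqref{support}, the assignment $[J]\mapsto s_\sigma\omega_J$ defines a map $K_\sigma\to\Omega_\sigma$. So the inclusion of the constants factors as
\begin{equation}\label{factor}
\mathrm{Tot}(\Lambda)\to\mathrm{Tot}(K)\to\mathrm{Tot}(\Omega).
\end{equation}

The complex $\mathrm{Tot}(\Lambda)$ is the augmented cochain complex of the order complex of $\mathcal P$, which is a $(k-2)$-sphere. Hence $H^{k-1}(\mathrm{Tot}(\Lambda))=\Lambda\neq0$.

The complex $\mathrm{Tot}(K)$ is acyclic. Indeed, its row belonging to $[J]$ is the augmented cochain complex of the poset $\{I\in\mathcal P:I\not\subseteq J\}$. This poset is contractible, by the inclusions $I\supseteq I\setminus J\subseteq[k]\setminus J$. So the composite \eqref{factor} is zero in cohomology.

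\smallskip
\noindent\textbf{Step 3: Frobenius.} Each $\Omega_\sigma$ is a $\phi$-stable direct summand of $\Omega$ which contains $\Lambda$. By Proposition \ref{weights} we have $H^0(\Omega_\sigma/\Lambda)=0$, and for $p\geq1$ the operator $\phi-1$ acts on $H^p(\Omega_\sigma/\Lambda)$ as the unit $2^p-1$. Therefore $\phi-1$ is invertible on $H^*(\mathrm{Tot}(\Omega/\Lambda))$. It is zero on $H^*(\mathrm{Tot}(\Lambda))$. The connecting homomorphism from the first group to the second commutes with $\phi$, so it vanishes. Thus the composite \eqref{factor} is injective in cohomology, which contradicts Step 2.
\end{proof}

\section{Main Results \& Applications}

\subsection{Main Theorems}

Throughout we assume that $n\geq2k$. We begin with a more precise form of the lower bounds.

\begin{thm}\label{lower}
There is an integer $C_2=C_2(k)$ such that, whenever $b\geq1$ and $n\geq b+C_2\alpha(b)$,\\
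\textup{(a)} $\ind(\wt G_{n,k})\geq kb-C_2\alpha(b)$;\\
\textup{(b)} $\TC(G_{n,k})\geq2kb-C_2\alpha(b)$;\\
\textup{(c)} $\imm(G_{n,k})\geq2kb-C_2\alpha(b)$.
\end{thm}
\begin{proof}
We apply Theorem \ref{div} to a group of rank $K$, where $K=k$, $2k$ and $k+1$ in the three cases. Let $c$ and $D$ belong to that rank, and put
\[
r=K\alpha(b),\qquad P=D^{cr+k},\qquad L=\deg P=O(\alpha(b)).
\]
Choose $e$ with $2L<2^e\leq4L$, and let $a=2^e\lfloor b/2^{e+1}\rfloor$. Then $\alpha(a)\leq\alpha(b)$ and $b-8L<2a\leq b$. For $C_2$ large the assertions are trivial if $a=0$, so let $a>0$. For $C_2$ large the hypothesis also gives
\begin{equation}\label{room}
a+L<\lfloor n/2\rfloor .
\end{equation}
Fix a monomial $x^\beta$ with odd coefficient in $P$. We use the following evident fact.

\smallskip
\noindent\textbf{Observation.} Suppose that the coefficient of $x^\mu$ in a polynomial $f$ has valuation $v$. Suppose also that every other monomial whose exponents differ from those of $x^\mu$ by at most $L$ has a coefficient of larger valuation. Then the coefficient of $x^{\mu+\beta}$ in $fP$ has valuation $v$.

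\smallskip
(a), (b) Suppose that the invariant in question is less than $2Ka$. By Lemmas \ref{odd} and \ref{extend} there is a nowhere zero equivariant map
\[
(S^{2\lfloor n/2\rfloor-1})^K\longrightarrow Ka\,\C_{[K]}\oplus\bigoplus_\chi k\,\C_\chi .
\]
Let $f=(x_1+\dots+x_K)^{Ka}$. By Theorem \ref{div}, every monomial with all exponents below $\lfloor n/2\rfloor$ has a coefficient in $fP$ that is divisible by $2^r$. By \eqref{legendre}, the coefficient of $x^\mu=(x_1\cdots x_K)^a$ in $f$ has valuation $K\alpha(a)-\alpha(Ka)<r$. Lemma \ref{digits} shows that the Observation applies. In view of \eqref{room}, the monomial $x^{\mu+\beta}$ gives a contradiction. So the invariant is at least $2Ka>Kb-8KL$.

(c) Suppose that $G_{n,k}$ immerses in $\R^m$ with normal bundle $\zeta$. Recall that $TG_{n,k}\oplus(\gamma\otimes\gamma)\cong n\gamma$. Pull back to $V_k(\R^n)/\Z_2^k$, where $\gamma$ is a sum of $k$ line bundles induced from $\R P^{n-1}$. For a large power $T$ of $2$, the bundle $2T\gamma$ is trivial there. So $(\gamma\otimes\gamma)\oplus(2T-n)\gamma$ is stably isomorphic to the sum of $\zeta$ and a trivial bundle of rank $2kT-m$. These two bundles have the same rank, which exceeds the dimension of the base when $T$ is large. Hence they are isomorphic.

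The first bundle thus has $2kT-m$ independent sections. Their linear combinations define a nowhere zero map on $S^{2kT-m-1}\times V_k(\R^n)$. Give the first sphere the label $0$. The map is then $\Z_2^{k+1}$-equivariant, with values in
\[
\bigoplus_{i}(2T-n)\R_{\{0,i\}}\ \oplus\ k\R_{\{0\}}\ \oplus\bigoplus_{i<j}2\R_{\{0,i,j\}}\qquad(i,j\in[k]).
\]
As $2T-n\leq2(T-a)$, Lemma \ref{extend} and Theorem \ref{div} give
\[
fP\in\big(2^r,\,x_0^{kT-\lceil m/2\rceil},\,x_1^{\lfloor n/2\rfloor},\dots,x_k^{\lfloor n/2\rfloor}\big),\qquad\text{where } f=\prod_{i=1}^k(x_0+x_i)^{T-a}.
\]

The coefficient of $x^\mu=x_0^{k(T-2a)}(x_1\cdots x_k)^a$ in $f$ is $\binom{T-a}{a}^k$. Since $\alpha(T-2a)=\alpha(T-a)-1$, its valuation is $k(\alpha(a)-1)<r$. The Observation applies, by \eqref{legendre} and Lemma \ref{digits} for $a$ and $T-2a$. By \eqref{room}, the exponent of $x_0$ in $x^{\mu+\beta}$ must then be at least $kT-\lceil m/2\rceil$. It is at most $k(T-2a)+L$. Therefore $m\geq4ka-2L-1$, which proves (c).
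\end{proof}

Taking $b=2^t$ and $n=2^t+C_2$, we see that $d-\cat(G_{n,k})$ is bounded along this sequence. The next result shows that it is unbounded in general.

\begin{thm}\label{upper}
With $d=k(n-k)$ we have
\[
\ind(\wt G_{n,k})\leq d+k^2-\lfloor k/2\rfloor\,\alpha(n-1),\qquad \cat(G_{n,k})\leq\tfrac12\big(d+\ind(\wt G_{n,k})\big).
\]
\end{thm}
\begin{proof}
We first construct an odd map on $\wt G_{n,2}$. Put $h=\lfloor(n-1)/2\rfloor$ and regard $\R^n$ as a real subspace of $\C^{h+1}$. By \cite{Ste,Muk}, the space $\C P^h$ embeds in $\R^{4h-\alpha(h)+1}$. So there is an embedding $\iota:\C P^h\to\R^e$ with $e=2n-\alpha(n-1)$.

To an oriented plane with positive orthonormal basis $u,v$ attach the Hermitian matrix
\[
i(uv^*-vu^*)=\tfrac12(u-iv)(u-iv)^*-\tfrac12(u+iv)(u+iv)^* .
\]
It is non-zero, depends only on the oriented plane, and changes sign with the orientation. It has at most one positive and at most one negative eigenvalue. Write it as $a_+P_+-a_-P_-$, where $a_\pm\geq0$ and $P_\pm$ are the projections onto two orthogonal complex lines. Then
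\[
g(u,v)=\big(a_+-a_-,\ a_+\iota(P_+)-a_-\iota(P_-)\big)\in\R^{e+1}
\]
is continuous, odd and nowhere zero on $\wt G_{n,2}$.

Now let $l=\lfloor k/2\rfloor$ and $m=kn-l\alpha(n-1)$. Regard $\R^{s+1}$ as the space of real polynomials of degree at most $s$. To a frame $(v_1,\dots,v_k)$ assign the product $g(v_1,v_2)\cdots g(v_{2l-1},v_{2l})$, multiplied by $v_k$ if $k$ is odd. This is a non-zero polynomial of degree at most $m$. It transforms by the determinant under $H=(O(2)\wr\Sigma_l)\times O(k-2l)$, the normalizer of a maximal torus of $O(k)$. So the pullback of $(m+1)\lambda$ along $V_k(\R^n)/H\to G_{n,k}$ has a nowhere zero section.

The fibre $O(k)/H$ has Euler characteristic $1$. By the Becker--Gottlieb transfer \cite{BG}, the stable cohomotopy Euler class of $(m+1)\lambda$ is killed by an element of degree $1$ in the ring $\pi_S^0(G_{n,k})$. Such an element is a unit, since $G_{n,k}$ is a connected finite complex. So this Euler class vanishes. A bundle of rank $m+1$ over a complex of dimension less than $2m$ has a nowhere zero section if its stable cohomotopy Euler class vanishes \cite[Part II, \S4]{CJ}. As $2m\geq kn>d$, we obtain the first inequality.

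For the second we use Dranishnikov's inequality $\cat(X)\leq\frac12(\dim X+\cat(u_X))$, where $u_X:X\to B\pi_1(X)$ classifies the universal cover \cite{Dra}. The universal cover of $G_{n,k}$ is $\wt G_{n,k}$. So $u_X$ factors up to homotopy through $\R P^s$ with $s=\ind(\wt G_{n,k})$, whence $\cat(u_X)\leq s$.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
Apply Theorem \ref{lower} with $b=n-\lceil C_2(1+\log n)\rceil$, noting that $\alpha(b)\leq1+\log n$. The finitely many $n$ with $b<1$ are covered by enlarging $C$. This gives all the lower bounds. The rest of Theorem A follows from Lemma \ref{odd}(i) and Theorem \ref{upper}. The upper bounds in Theorem B are the inequality $\TC\leq2\dim$ and Whitney's immersion theorem.
\end{proof}

We now turn to arbitrary representations and prove Theorem C.

\begin{thm}\label{BU}
There is a constant $C_3=C_3(k)$ with the following property. Let $N=2+\sum n_i$, and suppose that $\sum_{\chi\subseteq I}m_\chi\leq\sum_{i\in I}n_i-C_3\log N$ for all non-empty $I\subseteq[k]$. Then every $\Gamma$-map $\prod_iS^{n_i}\to\bigoplus_\chi m_\chi\R_\chi$ has a zero.
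\end{thm}
\begin{proof}
Suppose that there is such a map without zeros. Put $n_i'=\lceil n_i/2\rceil$. Restrict the map to $\prod S^{2n_i'-1}$, and enlarge its target to $\bigoplus\lceil m_\chi/2\rceil\C_\chi$. Let $r=\lceil C_1\log N\rceil$ and $m'_\chi=\lceil m_\chi/2\rceil+cr$. Theorem \ref{div} gives
\[
\prod_\chi\ell_\chi^{m'_\chi}\in(2^r,x_1^{n_1'},\dots,x_k^{n_k'}).
\]
For each non-empty $I$ we have
\[
\sum_{\chi\subseteq I}(m'_\chi+k)\leq\sum_{i\in I}n_i'-\tfrac12C_3\log N+\kappa(cr+k+1).
\]
If $C_3$ is large enough, then $m'_\chi$ and $n'_i$ satisfy \eqref{hall}. In particular $2+\sum m'_\chi\leq N$. This contradicts Theorem \ref{val}.
\end{proof}

\subsection{Homogeneous Bundles and Mass Partitions}

For a symmetric representation, the conditions of Theorem \ref{BU} reduce to a single inequality.

\begin{cor}\label{bundles}
There is a constant $C_4=C_4(k)$ with the following property. Let $U=\bigoplus_\chi m_\chi\R_\chi$, where $m_\chi$ depends only on $|\chi|$. If
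\[
\dim U\leq k(n-k)-C_4\log n,
\]
then every $\Gamma$-map $V_k(\R^n)\to U$ has a zero. In particular, let $U$ be a representation of $O(k)$ of such a dimension, with no non-zero vector fixed by the diagonal subgroup. Then every section of the associated bundle over $G_{n,k}$ vanishes somewhere.
\end{cor}
\begin{proof}
By Lemma \ref{extend} it suffices to consider maps from $(S^{n-1})^k$ to $U'=U\oplus\bigoplus_{i<j}\R_{\{i,j\}}$. The multiplicities $m'_\chi$ of $U'$ again depend only on $|\chi|$, and $\dim U'\leq k(n-1)-C_4\log n$. Since $\binom{|I|}{s}\leq\frac{|I|}{k}\binom ks$ for $s\geq1$, every non-empty $I$ satisfies
\[
\sum_{\chi\subseteq I}m'_\chi\leq\frac{|I|}{k}\dim U'\leq|I|(n-1)-\frac{C_4}{k}\log n .
\]
As $2+k(n-1)\leq n^2$, Theorem \ref{BU} applies when $C_4=2kC_3$. For the last assertion, a section is an $O(k)$-map $V_k(\R^n)\to U$, and the permutation matrices show that $m_\chi$ depends only on $|\chi|$.
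\end{proof}

By a \emph{mass} we mean a finite Borel measure which vanishes on hyperplanes. Together with Ramos's lower bound, the next result proves Corollary D.

\begin{cor}\label{ramos}
If $(2^k-1)j\leq k(n-k)-C_4\log n$, then any $j$ masses in $\R^n$ are simultaneously cut into $2^k$ equal parts by $k$ mutually orthogonal hyperplanes through the origin.
\end{cor}
\begin{proof}
Let $\mu_1,\dots,\mu_j$ be the masses. To a frame $(v_1,\dots,v_k)$ assign the numbers
\[
\int_{\R^n}\prod_{i\in\chi}\operatorname{sgn}\langle v_i,y\rangle\;d\mu_a(y)\qquad(1\leq a\leq j,\ \emptyset\neq\chi\subseteq[k]).
\]
By dominated convergence this defines a continuous $\Gamma$-map $V_k(\R^n)\to\bigoplus_\chi j\,\R_\chi$. It has a zero by Corollary \ref{bundles}. The numbers above are the non-trivial Fourier coefficients of the function on $\{\pm1\}^k$ which records the $\mu_a$-measures of the $2^k$ orthants. At a zero, this function is constant for every $a$.
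\end{proof}

\end{document}
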